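\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\hk}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Random differences in several dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a random set of Gaussian integers with $\omega(\log N)$ elements of size at most $N$. We prove that almost surely every dense subset of $\Z[i]$ contains a similar copy $x+dF$, with $d\in R$, of every finite set $F$. The same holds for every nondegenerate matrix pattern in every dimension.

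This comes from a mean ergodic theorem along random sets. It answers a problem of Frantzikinakis, at the optimal sparsity, for any number of commuting transformations $T_i$ such that all $T_i$ and $T_iT_j^{-1}$ are ergodic. For arbitrary commuting transformations we show that relatively weakly mixing extensions are relatively weakly mixing of all orders along $R$.
\end{abstract}
\maketitle

\section{Introduction}

Fix $s\ge1$ and probabilities $\sigma_1\ge\sigma_2\ge\cdots$. Form $R\subseteq\N^s$ by keeping each $d$ independently with probability $\sigma_{|d|}$, where $|d|$ is the largest coordinate of $d$, and put $R_N=R\cap[N]^s$. We always assume that
\begin{equation}\label{eq:size}
\E|R_N|/\log N\to\infty .
\end{equation}
For $s=1$ this holds as soon as $n\sigma_n\to\infty$.

A \emph{pattern} in $\Gamma=\Z^r$ is a tuple of homomorphisms $v_0,\dots,v_k:\Z^s\to\Gamma$. Its \emph{difference groups} are $\Gamma_{ij}=(v_i-v_j)(\Z^s)$ for $i\ne j$. We ask whether the multiple ergodic averages of a pattern change when $d$ is restricted to $R$. The exceptional null set must not depend on the system, so the system may be chosen after seeing $R$.

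The first case, that of $\mu(B\cap T_1^{-d}B\cap T_2^{-d}B)$ for commuting $T_1$ and $T_2$, already shows what is different in several dimensions. Besides the familiar obstructions from nilsystems, there are obstructions from mixing systems. In Ledrappier's example \cite{Led}, the two shifts act on
\[
\{x\in\F_2^{\Z^2}:x(m,n)+x(m+1,n)+x(m,n+1)=0\text{ for all }m,n\}.
\]
If $B=\{x(0,0)=1\}$, then the triple intersection is empty whenever $d$ is a power of $2$. The reason is that $1+t_1^d+t_2^d=0$ in $\F_2[t_1^{\pm},t_2^{\pm}]/(1+t_1+t_2)$. A random set should escape all such examples, because there are only countably many finitely generated modules and each contributes a set of density zero. The difficulty is to show that an arbitrary system has no further obstructions.

\begin{theorem}\label{thm:main}
Almost surely $R$ has the following property. Let $v_0=0,v_1,\dots,v_k$ be a pattern in $\Gamma=\Z^r$, and let $(X,\mu,T)$ be a measure-preserving $\Gamma$-system. Suppose that each $\Gamma_{ij}$ either has finite index in $\Gamma$ or acts ergodically. Then for all $f_1,\dots,f_k\in L^\infty(\mu)$,
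\[
\Big\|\E_{d\in R_N}\prod_{j=1}^kT^{v_j(d)}f_j-\E_{d\in[N]^s}\prod_{j=1}^kT^{v_j(d)}f_j\Big\|_2\to0 .
\]
\end{theorem}

Frantzikinakis \cite[Section 7]{Fra} asks whether a random sequence with $n\sigma_n\to\infty$ is good for multiple recurrence and convergence of commuting transformations $T_1,\dots,T_k$. Theorem \ref{thm:main} gives a positive answer for every $k$ when all $T_i$ and all $T_iT_j^{-1}$ ($i\ne j$) are ergodic, which is the setting of Frantzikinakis and Kra \cite{FrK}. The sparsity cannot be improved, since for $\sigma_n=1/n$ the conclusion already fails when $k=1$ (see \cite[Section 2]{FLW16}). Earlier results need polynomial density, for instance $\sigma_n=n^{-a}$ with $a<1/2$ for two commuting transformations \cite{FLW12}.

The main step is Theorem \ref{thm:rel}, which needs no ergodicity. It says that an extension which is relatively weakly mixing along the difference groups makes no contribution to the averages along $R$.

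\subsection{Application to Szemer\'edi's theorem with random differences}
For $(k+1)$-term progressions in $\Z$, random differences of density $n^{-a}$ are known to suffice when $a<2^{1-k}$ \cite{Chr,FLW12}, when $a<1/(k+1)$ \cite{FLW16}, when $a<2/(k+1)$ \cite{BDG,BCS}, and when $a<c/\log\log k$ for large $k$ \cite{Dah}. Frantzikinakis, Lesigne and Wierdl \cite{FLW16} conjectured that $n\sigma_n\to\infty$ is enough. Over $\F_p^n$, the lower bounds of Altman and Tung \cite{AT} come from polynomial obstructions, and their work raises the question of whether random differences meet obstructions of any other kind. Theorem \ref{thm:main} shows that for infinite sets and nondegenerate patterns in $\Z^r$ they do not.

\begin{theorem}[Random Szemer\'edi theorem for matrix patterns]\label{thm:sz}
Almost surely $R$ has the following property. Let $M_0,\dots,M_k$ be integer $r\times s$ matrices whose pairwise differences have rank $r$. Then every subset of $\Z^r$ of positive upper Banach density contains $\{x+M_0d,\dots,x+M_kd\}$ for some $x\in\Z^r$ and $d\in R$.
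\end{theorem}

For example, identify $\Z^s$ with the ring of integers $\mathcal O$ of a number field. Then every dense subset of $\mathcal O$ contains a set $x+dF$ with $d\in R$, for every finite $F\subset\mathcal O$. The case $\mathcal O=\Z$ is the conjecture just mentioned.

\subsection{Related work and further directions}
The closest work in method is OpenAI's solution of Rokhlin's problem for one transformation \cite{OAI}. It too passes from a least failing order to a square array in a sated extension, and from there to a countable group of unimodular functions. We use none of its results. We need a relative version that allows non-ergodic directions, and its concluding argument is special to $\Z$, as Ledrappier's example shows. Our conclusion is instead to recover a finitely generated module from the group, and then to count modules.

Sated extensions are due to Austin \cite{Aus}, and the use of intertwining Markov operators goes back to Ryzhikov \cite{Ryz}. Lemma \ref{lem:char} is a measurable form of the Toyoda--Bruck theorem on medial quasigroups. Lemma \ref{lem:untwist} borrows an idea from Fujiwara and Kapovich \cite{FuK}, and Section \ref{sec:main} uses Furstenberg's analysis of group extensions \cite{Fur77}.

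Two problems are not solved here. First, we do not remove the ergodicity hypothesis for commuting transformations, so we do not obtain homothetic copies $x+dF$, with $d\in R\subseteq\N$, of a general $F\subset\Z^r$. Theorem \ref{thm:rel} reduces that problem to towers of extensions, each compact along one difference group. Second, our results concern a fixed system or a fixed infinite set. They give no threshold in $[N]^r$ or in $\F_p^n$.

\subsection{Organisation of the paper}
Section \ref{sec:prelim} isolates the two properties of $R$ that we use and sets up the limit objects. Section \ref{sec:rel} proves Theorem \ref{thm:rel}. Theorems \ref{thm:main} and \ref{thm:sz} are deduced in Sections \ref{sec:main} and \ref{sec:sz}.

\subsection{Notation, conventions}
A \emph{system} is a standard probability space with a measure-preserving action $(T^h)_{h\in\Gamma}$, not necessarily ergodic. We identify factors with invariant $\sigma$-algebras. For a factor $W$ of $X$ we write $\mu_w$ for the fibre measures. Fibrewise statements hold almost everywhere, and countable families defined in each fibre are enumerated measurably. Functions are real until Lemma \ref{lem:char}.

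\section{Preliminaries}\label{sec:prelim}

\subsection{Generic sequences}
An \emph{exponential datum} consists of a finitely generated abelian group $A$, a finitely generated $\Z[A]$-module $\mathfrak M$, elements $\xi_0,\dots,\xi_k\in\mathfrak M$, and linear maps $\theta_0,\dots,\theta_k:\R^s\to A\otimes\R$. We write $A$ additively, let $a\in A$ act as $t^a$, and fix a norm on $A\otimes\R$. The associated solution sets are
\[
S(C)=\Big\{d\in\Z^s:\ \sum_jt^{a_j}\xi_j=0\text{ for some }a_j\in A\text{ with }\|a_j-\theta_jd\|\le C\Big\}.
\]

\begin{definition}
A sequence $(\nu_N)$ of finitely supported probability measures on $\Z^s$ is \emph{generic} if:
\begin{enumerate}
\item[(G1)] for every nilsequence $\psi$ on $\Z^s$, the integral $\int\psi\,d\nu_N$ tends to the mean of $\psi$;
\item[(G2)] if all the sets $S(C)$ of an exponential datum have upper Banach density zero, then $\nu_N(S(C))\to0$ for every $C$.
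\end{enumerate}
\end{definition}

Every asymptotically translation-invariant sequence is generic. By (G1) and the spectral theorem, the mean ergodic theorem holds along every generic sequence.

\begin{lemma}[Random sets are generic]\label{lem:random}
Let $\nu_N$ be uniform on $R_N$. Almost surely both $(\nu_N)$ and $(\nu_N\times\nu_N)$ are generic.
\end{lemma}
\begin{proof}
Let $\bar\nu_N$ be the probability measure on $[N]^s$ proportional to $\sigma_{|d|}$. It is an average of uniform measures on cubes, with vanishing weight on bounded cubes. So $\bar\nu_N$ and $\bar\nu_N\times\bar\nu_N$ are generic. Given families $\mathcal F_N$ of $N^{O(1)}$ functions bounded by $1$, Bernstein's inequality, \eqref{eq:size} and the Borel--Cantelli lemma show that almost surely
\begin{equation}\label{eq:gc}
\max_{F\in\mathcal F_N}\Big|\int F\,d\nu_N-\int F\,d\bar\nu_N\Big|\to0 .
\end{equation}
Applying this to sections gives the same statement for the product measures. It remains to see that countably many sequences of families suffice.

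Every nilsequence is a uniform limit of sequences $F(g(d)\Lambda)$, where $G/\Lambda$ and the Lipschitz function $F$ come from a countable list, $G$ is connected and simply connected, and $g$ is polynomial. Bound the degree and the coefficients of $g$. Then on $[N]^s$ the sequence is $N^{O(1)}$-Lipschitz in these coefficients, so a net of size $N^{O(1)}$ gives (G1).

By the Hilbert basis theorem there are countably many triples $(A,\mathfrak M,(\xi_j))$ up to isomorphism. Fix one, and bound the norms of the $\theta_j$. There is a net of size $N^{O(1)}$ in which every $\theta$ has an approximant $\theta'$ with
\[
S_\theta(C)\subseteq S_{\theta'}(C+1)\subseteq S_\theta(C+2)\quad\text{on }[N]^s .
\]
Applying \eqref{eq:gc} to the middle sets, for integers $C$, gives (G2).
\end{proof}

The next lemma supplies the hypothesis of (G2).

\begin{lemma}[Few solutions]\label{lem:few}
Suppose that $\xi_0\ne0$. Suppose also that if a subgroup $\Lambda\le A$ fixes a nonzero element of $\mathfrak M$, then its real span contains none of the spaces $(\theta_l-\theta_0)(\R^s)$, $1\le l\le k$. Then every $S(C)$ has upper Banach density zero.
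\end{lemma}
\begin{proof}
Write $A=\Z^u\times A_{\rm tor}$ and suppose the conclusion fails. Choose witnesses $a_j(d)$. On some $S'\subseteq S(C)$ of positive upper Banach density, each $a_j(d)$ has a fixed torsion part and each $a_j(d)-\theta_jd$ lies in a fixed cube of side $1/4$. Let $m_j(h)\in\Z^u$ be a nearest lattice point to $\theta_jh$. Then $a_j(d+h)=a_j(d)+m_j(h)$ whenever $d,d+h\in S'$.

Let $\mathfrak p$ be an associated prime of $\Z[A]\xi_0$, and let $\Lambda=\{a:t^a-1\in\mathfrak p\}$. This group fixes a nonzero element. Hence for each $l\ge1$, the $h$ with $m_0(h)-m_l(h)\in\Lambda$ lie within bounded distance of a proper subspace. On the other hand, the $h$ for which $S'\cap(S'-h)$ has positive upper Banach density form a syndetic set. So we can successively choose $h_1,\dots,h_k$ with $m_0(h_l)-m_l(h_l)\notin\Lambda$ such that $S'$ contains a cube $\{d+\sum_l\omega_lh_l:\omega\in\{0,1\}^k\}$.

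Multiply the equation at the vertex $\omega$ by $\prod_{l:\,\omega_l=0}(-t^{m_l(h_l)})$ and sum over $\omega$. The terms with $j\ge1$ cancel, leaving
\[
\prod_{l=1}^k\big(t^{m_0(h_l)}-t^{m_l(h_l)}\big)\xi_0=0 .
\]
Thus the product lies in $\mathfrak p$, although none of its factors does.
\end{proof}

\subsection{Mixing pairs}
Fix a pattern. A \emph{pair} $(X,W)$ is a system with a factor. Call it \emph{mixing} if $X\to W$ is relatively weakly mixing for each $\Gamma_{ij}$. We use the following standard consequences of Furstenberg--Zimmer theory \cite[Chapter 6]{Fur81}, \cite{Zim}.
\begin{enumerate}
\item[(M1)] Mixing pairs are closed under base change $(X\times_WW',W')$, relative products over $W$, intermediate factors, increasing joins over $W$, and passage to ergodic components.
\item[(M2)] For every pair $(Y,W)$ there is a factor $W\subseteq W^+\subseteq Y$ such that $(Y,W^+)$ is mixing and $W^+$ is reached from $W$ by a transfinite tower of extensions, each compact for some $\Gamma_{ij}$. If $X\subseteq Y$ and $(X,W)$ is mixing, then $X$ and $W^+$ are independent over $W$.
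\end{enumerate}

\subsection{Limit spaces}
Fix also a sequence $(\nu_N)$ and a nonprincipal ultrafilter. For a system $(Y,\mu)$, let $\wh Y$ be the ultraproduct of the spaces $(Y\times\Z^s,\mu\times\nu_N)$, with its Loeb measure. The group $\Gamma$ acts through $Y$. A factor $W$ of $Y$ gives a sub-$\sigma$-algebra $\wh W$, and conditional expectation onto $\wh W$ commutes with ultralimits.

For $f\in L^\infty(Y)$, let $f[j]$ be the ultralimit of $(y,d)\mapsto f(T^{v_j(d)}y)$. There is an equivariant $Y$-valued random variable $y[j]$ on $\wh Y$, with law $\mu$, such that $f[j]=f(y[j])$. It generates a $\sigma$-algebra $Y[j]$. The following facts hold for each $N$, and hence in the limit.
\begin{enumerate}
\item[(L1)] $\E(f[j]\mid\wh W)=\E(f\mid W)[j]$. That is, $Y[j]$ and $\wh W$ are independent over $W[j]$.
\item[(L2)] If factors $X_i$ are independent over $W$, then the $\wh X_i$ are independent over $\wh W$.
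\end{enumerate}

\section{Relative results}\label{sec:rel}

This section proves the following.

\begin{theorem}[Relative weak mixing of all orders]\label{thm:rel}
Let $(\nu_N)$ be generic, let $v_0,\dots,v_k$ be any pattern, and let $(X,W)$ be a mixing pair. For all $f_0,\dots,f_k\in L^\infty(X)$,
\[
\int\Big\|\E\Big(\prod_jT^{v_j(d)}f_j\,\Big|\,W\Big)-\prod_jT^{v_j(d)}\E(f_j\mid W)\Big\|_2\,d\nu_N(d)\to0 .
\]
\end{theorem}

The case $k=0$ is trivial, and $k=1$ is the mean ergodic theorem on $X\times_WX$. So let $k\ge2$, assume the theorem for all patterns with fewer points, and suppose that it fails for $(X,W)$. We may assume that $v_0=0$ and that the $\Gamma_{ij}$ generate $\Gamma$. Fix an ultrafilter along which the displayed quantity has a positive limit. We will construct an exponential datum that violates (G2).

\subsection{Edges, squares and sated pairs}
Let $\lambda$ be the conditional law of $(x[0],\dots,x[k])$ given $\wh W$, and put $w_j=w[j]$. We call $e=(w_0,\dots,w_k,\lambda)$ an \emph{edge}, and also write $e$ for the measure $\lambda$. The law of $e$ defines a system $E$. The induction hypothesis, the mean ergodic theorem and the assumed failure give, respectively:
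\begin{enumerate}
\item[(E1)] Under $\lambda$, any $k$ coordinates are independent, and the $j$th has law $\mu_{w_j}$.
\item[(E2)] The points $w_i,w_j$ are independent over the $\Gamma_{ij}$-invariant factor of $W$, on which they agree.
\item[(E3)] With positive probability, $\lambda$ is not a product measure.
\end{enumerate}
A \emph{$j$-edge through $w$} is an edge sampled conditionally on $w_j=w$. Let
\[
P_e^j:L^2(\mu_{w_j})\to\bigotimes_{l\ne j}L^2(\mu_{w_l})
\]
be conditional expectation under $\lambda$, and let $Q_e^j=(P_e^j)^*P_e^j$. This is a positive contraction.

Let $Y$ be the system of tuples $(e,x_0,\dots,x_k)$, where $(x_0,\dots,x_k)$ is sampled from $e$. The \emph{square} is the array $x_{ji}=x_i[j]$ on $\wh Y$, conditioned on $\wh E$. Row $j$ has law $b_j=e[j]$. The law of column $i$ is the edge $a_i$ computed from the copy $(x_i,w_i)$ of $(X,W)$ inside $Y$. From (E1), (L2) and (L1) we obtain:
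\begin{enumerate}
\item[(S1)] Any $k$ columns are independent.
\item[(S2)] Given $w=w_i[j]$, the edges $b_j$ and $a_i$ are independent. They are an $i$-edge and a $j$-edge through $w$, respectively.
\end{enumerate}

A pair $(X',W')$ \emph{extends} $(X,W)$ if $X\subseteq X'$, $W\subseteq W'$, and $X$ and $W'$ are independent over $W$. This relation is transitive and preserves (E3). Call $(X,W)$ \emph{sated} if for every extension, every $j$ and every $f\in L^2(X)$,
\begin{equation}\label{eq:sated}
\E\Big(f[j]\,\Big|\,\wh{W'}\vee\bigvee_{l\ne j}X'[l]\Big)=\E\Big(f[j]\,\Big|\,\wh W\vee\bigvee_{l\ne j}X[l]\Big).
\end{equation}

\begin{lemma}[Sated extensions]
Every mixing pair has a sated mixing extension.
\end{lemma}
\begin{proof}
Call the norm of the left side of \eqref{eq:sated} the energy of $(f,j)$. It is at most $\|f\|_2$ and does not decrease under extension. Since the $\sigma$-algebras are nested, \eqref{eq:sated} is equivalent to equality of energies. By (M1) and (M2), replacing $W'$ by $W'^+$ turns any extension of a mixing pair into a mixing extension, with no loss of energy.

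Construct a chain of mixing extensions $(X_n,W_n)$. At step $n$, bring the energy of one pair $(f,j)$ to within $1/n$ of its supremum over all further extensions. Arrange that each $j$, and each $f$ in a countable dense subset of each $L^2(X_m)$, are treated together infinitely often. The inverse limit is mixing by (M1). Every extension of it extends every $(X_n,W_n)$, and so cannot increase any energy.
\end{proof}

From now on $(X,W)$ is sated.

\subsection{A zero--one law}
For an edge $b$, write $\Psi_b(f_0,\dots,f_k)=\int f_0\otimes\dots\otimes f_k\,db$.

\begin{lemma}[Zero--one law]\label{lem:01}
Almost surely in the square, for every $j$ the form
\begin{equation}\label{eq:move}
\Psi_{b_j}(f_0,\dots,Q^j_{a_i}f_i,\dots,f_k)
\end{equation}
does not depend on $i$. Moreover, almost every $Q^j_e$ is a projection.
\end{lemma}
\begin{proof}
Fix $j$. Write $u_i=x_{ji}$, let $y_i$ be the rest of column $i$, and put $Q_i=Q^j_{a_i}$. Let $J$ be a set of $k$ columns and let $i\in J$. The factor $W'=(e,x_{J\setminus\{i\}})$ of $Y$ is independent of $x_i$ over $w_i$. So $(Y,W')$ extends the $i$th copy of $(X,W)$, and \eqref{eq:sated} gives
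\[
\E(f(u_i)\mid y,u_{J\setminus\{i\}})=\E(f(u_i)\mid y_i).
\]
Applying this repeatedly, we get $\E(\prod_{i\in J}f_i(u_i)\mid y)=\prod_{i\in J}\E(f_i(u_i)\mid y_i)$. By (L1) for the factor $(e,x_J)$, the variables $y_J$ and $u$ are independent given $u_J$. Together with (S1), this shows that the self-adjoint operator $F\mapsto\E(\E(F\mid y)\mid u)$ on $L^2(b_j)$ acts on functions of $u_J$ as $\bigotimes_{i\in J}Q_i$.

Let each $Q_i$ act on the $i$th argument of $\Psi_{b_j}$. For polynomials $p,p'$ in these commuting operators, write $p\equiv p'$ if $\Psi_{b_j}\circ p=\Psi_{b_j}\circ p'$. This relation is preserved by multiplication. Moving the self-adjoint operator above from $f_i$ to the product of the other functions gives
\[
Q_i\equiv\prod_{l\ne i}Q_l\qquad\text{for every }i.
\]
Hence $Q_i^2\equiv Q_0\cdots Q_k$ for every $i$. Approximating the square root uniformly by polynomials on $[0,1]$ gives $Q_i\equiv Q_l$, which is the first assertion.

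It follows that $Q_j\equiv Q_j^k$, that is, $P^j_{b_j}(Q_j-Q_j^k)=0$. By (S2), $a_j$ and $b_j$ are independent $j$-edges through one point $w$. So the range of $Q_j-Q_j^k$ lies in the space of vectors killed by $Q^j_b$ for almost every $j$-edge $b$ through $w$. This space is separable and depends only on $w$, so $Q_j$ almost surely kills it. Thus $Q_j^2=Q_j^{k+1}$. As $k\ge2$ and $0\le Q_j\le1$, the operator $Q_j$ is a projection.
\end{proof}

\begin{lemma}[Types]\label{lem:types}
For each $w$ there is a countable family $(H_\tau)_{\tau\in\Theta_w}$ of mutually orthogonal spaces of mean-zero functions in $L^2(\mu_w)$, equivariant in $w$, with the following properties. For almost every $j$-edge $e$ through $w$, the range of $Q_e^j$ is the sum of the constants and some of the $H_\tau$. Each $H_\tau$ occurs in this way with positive probability, for some $j$.
\end{lemma}
\begin{proof}
In the square, fix $j$ and distinct $i,l,m$, and write $b=b_j$. For $f$ in the $l$th fibre space, regard the tensor $P^l_bf$ as a Hilbert--Schmidt operator $M_f$ from the $i$th space to the tensor product of the spaces other than the $i$th and $l$th. By Lemma \ref{lem:01}, $M_fQ^j_{a_i}=Q^j_{a_m}M_f$. So $Q^j_{a_i}$ commutes with the compact operator $M_f^*M_f$. Summing over $f$ in an orthonormal basis shows that it commutes with $Q^i_b$.

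By (S2), the projections of two independent edges through $w$ therefore commute. Hence the supports of their laws, in the strong topology, generate an abelian von Neumann algebra. For almost every $b$, this algebra commutes with the compact operators $M_f^*M_f$, whose ranges span the range of $Q^i_b$. So the closed span of all these ranges is a direct sum of joint eigenspaces. Take the $H_\tau$ to be these eigenspaces within the mean-zero functions.
\end{proof}

Put $\Phi^j(e,\tau)=1$ if $H_\tau$ lies in the range of $Q^j_e$, and $\Phi^j(e,\tau)=0$ otherwise. Say that $e$ \emph{links} $(\tau_0,\dots,\tau_k)$ if $\Psi_e$ is nonzero on $H_{\tau_0}\times\dots\times H_{\tau_k}$. In that case $\Phi^j(e,\tau_j)=1$ for all $j$. Conversely, if $\Phi^j(e,\tau_j)=1$, then by (E1) the operator $P_e^j$ maps $H_{\tau_j}$ isometrically into the sum of the spaces $\bigotimes_{l\ne j}H_{\tau_l}$ over the linked tuples containing $\tau_j$. In these terms, \eqref{eq:move} implies that
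\begin{equation}\label{eq:link}
\Phi^j(a_0,\tau_0)=\dots=\Phi^j(a_k,\tau_k)\quad\text{whenever $b_j$ links }(\tau_0,\dots,\tau_k).
\end{equation}

\subsection{A factor with an exact relation}
Let $Z$ be the $\Gamma$-invariant factor of $W$, with points $z$. Next we show that whether a type takes part in an edge depends only on the type, on $z$ and on the difference $d$.

\begin{lemma}[Exact factor]\label{lem:latin}
There are an event $R'\in\wh Z$ of positive measure and a factor $W\subseteq V\subseteq X$ with the following property. Almost surely on $R'$, the fibres $V_{w_j}$ are nontrivial, and under the restriction of $\lambda$ to them any $k$ coordinates determine the remaining one.
\end{lemma}
\begin{proof}
\emph{Paths.} Fix $i$ and start at $w\in W$. For each $l\ne i$ in turn, sample an $i$-edge through the current point, then an independent $l$-edge through its $l$th point, and move to the $i$th point of this second edge. These paths form a system $\Pi$. By (E2), the $l$th step has as its transition operator the projection onto the $\Gamma_{il}$-invariant functions. These projections commute and their product is $\E(\cdot\mid Z)$. So the endpoint $w'$ is independent of $w$ over $Z$.

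Say that a path \emph{carries} $\tau\in\Theta_w$ to $\tau'\in\Theta_{w'}$ if a chain of linked tuples along its edges joins them. Let $K(\tau,\tau')$ be the probability of this given $w$ and $w'$. There are only countably many types over each point. So, almost surely, a type that occurs in one $l$-edge also occurs with positive probability in an independent $l$-edge through the same point. Thus $K(\tau,\cdot)$ is not almost everywhere zero if $\tau$ occurs in $i$-edges. Every type is covered by some $i$.

\emph{Dependence on the difference.} Fix $j$. In $\wh\Pi$, the two endpoints give copies $\wh W$ and $\wh{W'}$, which are independent over $\wh Z$, and hence edges $a$ and $a'$. Apply \eqref{eq:link} along each edge of the path $\Pi[j]$. We find that $\Phi^j(a,\tau)=\Phi^j(a',\tau')$ whenever this path carries $\tau$ to $\tau'$. Conditioning on $\wh W\vee\wh{W'}$ and using (L1) gives
\[
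K(\tau,\tau')\Phi^j(a,\tau)=K(\tau,\tau')\Phi^j(a',\tau').
\]
Sum over $\tau'$ with summable positive weights, and condition on $\wh W$. The left side becomes $\Phi^j(a,\tau)$ times a positive function of $\tau$. The right side becomes measurable for $\wh Z\vee W[j]$, as one sees by approximating $K$ by sums of products of functions of $w[j]$ and $w'[j]$. So $\Phi^j(a,\tau)$ is measurable for $\wh Z\vee W[j]$.

Consequently there is a $\wh Z$-measurable variable $\iota$, with values in a standard space $\Omega$ fibred over $Z$, and there are sets $D^j(\tau)\subseteq\Omega_z$ such that
\[
\Phi^j(a,\tau)=1\iff\iota\in D^j(\tau).
\]
All copies of $Z$ in $E$ coincide, and by (L1) the variables $\iota$ and $b_j$ are independent given $z$. So \eqref{eq:link} says that $D^j$ is constant on linked tuples, up to null sets. In particular $D^j(\tau)=D^j(\tau')$ when $K(\tau,\tau')>0$. Over a given $z$, almost every value of $D^j$ is therefore taken on a set of types of positive measure, so there are only countably many values. Fix representatives for them, measurably in $z$, and put $D(\tau)=\bigcap_jD^j(\tau)$.

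\emph{The factor.} If $a$ links $(\tau_0,\dots,\tau_k)$, then $\iota\in D^j(\tau_j)=D^j(\tau_0)$ for every $j$, so $\iota\in D(\tau_0)$. By (E3) this happens with positive probability. Hence, for a set of $z$ of positive measure, one of the countably many values of $D$ is non-null. Choose one, $R'_z$, measurably, and put $R'=\{\iota\in R'_z\}$.

Over these $z$, consider the sum of the constants and those $H_\tau$ with $D(\tau)\supseteq R'_z$. It consists of the $f\in L^2(\mu_w)$ that are fixed by $Q^j_a$ for every $j$ and almost every $j$-edge through $w$ with $\iota\in R'_z$. To be fixed by $Q_a^j$ means that $f(x_j)$ is almost surely a function of the other coordinates. So this space is $L^2(V_w)$ for a $\sigma$-algebra $V_w$, which is equivariant in $w$. Take $V_w$ trivial over the remaining $z$. Since $D$ is constant on linked tuples, on $R'$ each $P^j_a$ maps $L^2(V_{w_j})$ isometrically into $\bigotimes_{l\ne j}L^2(V_{w_l})$, as required.
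\end{proof}

\begin{lemma}[Characters]\label{lem:char}
There is an equivariant family of countable groups $\cN_w$ of unimodular functions on $V_w$, taken modulo constants, such that $\cN_w$ is an orthonormal basis of the complex space $L^2(V_w)$. Almost surely on $R'$, every $\chi_j\in\cN_{w_j}$ extends to a tuple $(\chi_l)\in\prod_l\cN_{w_l}$ for which $\prod_l\chi_l(x_l)$ is $\lambda$-almost surely constant.
\end{lemma}
\begin{proof}
In this proof, edges are edges of $(V,W)$ conditioned on $R'$. This conditioning only reweights the ergodic components of $W$. Form the square from these edges, and restrict $\wh E$ to $R'$ as well. Then (S1) and (S2) still hold. Now $Y$ is the relative product over $E$ of any $k$ of its coordinates, so $(Y,E)$ is mixing. By the induction hypothesis, any $k$ rows are also independent.

Given an edge and indices $j\ne l$, let $y$ denote the other $k-1$ coordinates. Conditionally on $y$, the variables $x_l$ and $x_j$ keep their laws and determine each other. This gives a measure isomorphism $L_y:V_{w_l}\to V_{w_j}$. For independent $y$ and $y'$, call $L_yL_{y'}^{-1}$ a \emph{translation} of $V_{w_j}$.

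\emph{Translations commute.} In the square, fix rows $j\ne l$ and columns $i\ne m$, and let $\rho$ denote the other $k-1$ rows. Given $\rho$, row $j$ is obtained from row $l$ by applying $L_{\rho_n}$ in each column $n$. This map sends $b_l$ to $b_j$, because any $k$ rows are independent. Obtain $\rho'$ by resampling $\rho$ given its entries outside columns $i$ and $m$. Put $\alpha_n=L_{\rho'_n}L_{\rho_n}^{-1}$. Then $(\alpha_0,\dots,\alpha_k)$ preserves $b_j$, and $\alpha_n$ is the identity for $n\ne i,m$.

It follows that $\alpha_iL_y=L_y\alpha_m$ for the maps $L_y$ of $b_j$ from position $m$ to position $i$. So $\alpha_i$ commutes with the corresponding translations of $b_j$. By (S1), $\rho_i$ and $\rho'_i$ are independent, so $\alpha_i$ is a typical translation of $a_i$. By (S2), two independently sampled translations of $V_w$ commute almost surely. Hence the supports of their laws generate an abelian group $\mathcal T_w$ of automorphisms of $V_w$.

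\emph{Eigenfunctions.} For an edge and a bounded function $g$, define $M_g\varphi=\E_y\,g(y)\,\varphi\circ L_y$. This operator is Hilbert--Schmidt, with kernel $\E(g(y)\mid x_j,x_l)$. The operators $M_g^*M_g$ are compact, are weighted averages of translations, and have no common kernel. So $L^2(V_w)$ has an orthonormal basis of joint eigenfunctions of $\mathcal T_w$.

Suppose $\varphi$ is an eigenfunction of the translations from just one edge and one pair $(j,l)$. Then the functions $\varphi\circ L_y$ are proportional and have equal norms, so
\begin{equation}\label{eq:split}
\varphi(x_j)=\varphi_l(x_l)\psi(y)\qquad\text{with }|\psi|=1 .
\end{equation}
Since $x_j$ and $x_l$ are independent, $|\varphi|$ is constant. For the same reason, invariant functions are constant, so the joint eigenspaces of this one family are one-dimensional. Thus the unimodular joint eigenfunctions of $\mathcal T_w$, modulo constants, form a group $\cN_w$ and an orthonormal basis.

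For $\varphi\in\cN_{w_j}$, equation \eqref{eq:split} holds for every $l\ne j$, so $\varphi(x_j)=\prod_{l\ne j}\varphi_l(x_l)$. This identity shows that $\varphi_l$ is an eigenfunction of the translations of $V_{w_l}$ from the same edge. Its eigenspace is one-dimensional and $\mathcal T_{w_l}$ is abelian, so $\varphi_l\in\cN_{w_l}$.
\end{proof}

We now discard the functions and keep the algebra. A \emph{module} over $W$ is a measurable family of countable abelian groups $\cN_w$, written additively, with a $\Gamma$-action by isomorphisms $T^h:\cN_w\to\cN_{T^hw}$. Enumerate its elements by sections, and let $F_n(w)$ be the set of values of the first $n$. A \emph{relation} at $(w,d)$ is a tuple $\chi_j\in\cN_{T^{v_j(d)}w}$ such that
\[
\sum_jT^{-v_j(d)}\chi_j=0 .
\]

\begin{proposition}[Algebraic form of the failure]\label{prop:alg}
There are an ergodic system $(W,\mu)$, a nonzero module $\cN$ over it, a number $\delta>0$, and probability measures $\nu'_N\le\nu_N/\delta$, defined for infinitely many $N$, with the following properties.
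\begin{enumerate}
\item[(a)] Fix $j$, a section $\chi$ and $\varepsilon>0$. For some $n$ and all large $N$, with $\mu\times\nu'_N$-probability at least $1-\varepsilon$ there is a relation with entries in $F_n$ whose $j$th entry is $\chi(T^{v_j(d)}w)$.
\item[(b)] Fix $n$. With $\mu\times\nu_N$-probability $1-o(1)$, every relation with entries in $F_n$ that has a zero entry is zero.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $\cN$ from Lemma \ref{lem:char}. The integral over $V_w$ of a product of characters has modulus $1$ if their sum in $\cN_w$ is zero, and vanishes otherwise. So (b) holds on almost every ergodic component of $W$, by the induction hypothesis. Also, the tuples in Lemma \ref{lem:char} are ultralimits of relations.

It remains to choose a component for (a). Represent $R'$ by sets $R'_N\subseteq Z\times\Z^s$ of measure greater than $3\delta$, lying over components on which $\cN\ne0$. For each $m$ choose $n_m$ so that, outside a part of $R'$ of measure less than $\delta4^{-m}$, each of the first $m$ sections, in each position, extends to a relation with entries in $F_{n_m}$. For each $m_0$ there are arbitrarily large $N$ at which these bounds hold for all $m\le m_0$. For such $N$, Markov's inequality gives a set of $z$ of measure at least $\delta$ on which the slice of $R'_N$ has $\nu_N$-measure at least $\delta$, and the $m$th exceptional set has conditional measure at most $2^{-m}$ for all $m\le m_0$. By Fatou's lemma, a set of $z$ of positive measure qualifies for infinitely many $m_0$. Take a typical such component, and let $\nu'_N$ be $\nu_N$ conditioned on its slice.
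\end{proof}

\subsection{Removing the dependence on the base}
The module $\cN$ varies with $w$, and there are uncountably many such objects, so (G2) does not yet apply. We will show that, up to bounded errors, $\Gamma$ acts through a finitely generated abelian group of automorphisms of a single fibre.

Form limit spaces using $\nu'_N$ and an ultrafilter on its index set. By (a) and (b), the limiting relations at a point of $\wh W$ form a subgroup of $\prod_j\cN_{w_j}$ that projects bijectively onto each factor. We obtain equivariant random isomorphisms $\kappa_l:\cN_{w_0}\to\cN_{w_l}$. The pair $(w_0,w_l)$ has marginals $\mu$, and its law is at most $\delta^{-1}$ times the law in (E2).

The \emph{walk} from $w$ applies $\kappa_1,\dots,\kappa_k$ in turn, each sampled afresh from the current point. Since $W$ is ergodic, its endpoint has a density bounded by $\delta^{-k}$. The same construction applies to the pullback of $\cN$ to any ergodic extension $W'$ of $W$. From almost every starting point, the moves over $W'$ project to those over $W$.

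Give the set of pairs $(w,\chi)$ the product of $\mu$ and counting measure. Call a subset \emph{closed} if it is almost surely preserved by each $\kappa_l^{\pm1}$. Choose $n_0$ and a set $B$ of pairs with $\chi\ne0$, of positive measure, from which the walk ends in $F_{n_0}$ with probability at least $1/2$. Let $O$ be the set of pairs from which some sequence of moves $\kappa_l^{\pm1}$ reaches $B$ with positive probability. Let $\cM\ne0$ be the submodule generated by $O$. Then $O$ is closed, and so is $\cM$, because the moves are additive and equivariant. From now on $F_n$ means $F_n\cap\cM$.

Consider random isomorphisms between two fibres of $\cM$, each lying over a point with law $\mu$. A family of these is \emph{tight} if for all $n$ and $\varepsilon$ there is $n'$ such that each member, and its inverse, maps $F_n$ into $F_{n'}$ with probability at least $1-\varepsilon$. Finite families are tight. So are compositions of boundedly many tight families, however they are coupled.

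\begin{lemma}[Discreteness]\label{lem:disc}
Over an ergodic extension $W'$ of $W$, every tight family of equivariant automorphisms of $\cM$ is finite, up to equality almost everywhere.
\end{lemma}
\begin{proof}
Pull $O$ and $B$ back to $W'$. A non-null closed subset of $O$ meets $B$ in positive measure. By the density bound for the walk, it then meets $F_{n_0}$ in measure at least $\delta^k/2$. Since $F_{n_0}$ has measure at most $n_0$, the set $O$ is a finite union of minimal closed sets.

If $\alpha$ and $\beta$ are equivariant automorphisms, then $\alpha-\beta$ maps relations to relations. A limiting relation with a zero entry is zero, so the set where $\alpha=\beta$ is closed. On each minimal closed set, $\alpha$ and $\beta$ therefore agree almost everywhere or differ almost everywhere.

Fix a subset of finite positive measure in one minimal set. By tightness there is $n$ such that every member of the family maps at least half of this subset into $F_n$. Distinct restrictions take distinct values almost everywhere, so there are at most $2n$ of them. As $O$ generates $\cM$, the family is finite.
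\end{proof}

\begin{lemma}[Tight transport]\label{lem:transport}
There are a finite-index subgroup $\Gamma_0\le\Gamma$, an ergodic extension $W'$ of $W$, and a tight family of equivariant isomorphisms $\gamma_h:\cM_{T^hw}\to\cM_w$, $h\in\Gamma_0$, defined over $W'$.
\end{lemma}
\begin{proof}
The two ends $w,w'$ of the walk have a bounded invariant density on $W\times W$. It is therefore a function of $\pi(w')-\pi(w)$, where $\pi$ is the map to the Kronecker factor. Following the walk by its reverse gives a symmetric continuous density that is positive at $0$. Some convolution power of this density is bounded below on an open subgroup $K_0$. Reweighting by an invariant function, we get an equivariant random isomorphism $\kappa:\cM_w\to\cM_{w'}$, where $(w,w')$ has law $\mu\times\mu$ conditioned on $\pi(w')-\pi(w)\in K_0$.

Let $\Gamma_0$ be the stabiliser of $K_0$. For $h\in\Gamma_0$, the pair $(T^hw,w')$ has the same law as $(w,w')$. Given $w$ and $w'$, sample copies $\kappa$ for $(T^hw,w')$ and $\kappa'$ for $(w,w')$ independently, and put $\gamma_h=\kappa'^{-1}\kappa$. This family is tight, and each $\gamma_h$ is defined over an extension of $W$.

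Take $\varepsilon=8^{-n}$ in the definition of tightness. By Markov's inequality, each of these extensions has an ergodic component on which the same bounds hold with $\varepsilon=2^{-n}$, for all $n$. Let $W'$ be an ergodic joining of these components over $W$.
\end{proof}

\begin{lemma}[Untwisting]\label{lem:untwist}
There are a finitely generated abelian group $A$ of equivariant automorphisms $t^a$ of $\cM$ over $W'$, a homomorphism $\theta:\Gamma\to A\otimes\R$, and elements $c_h\in A$ with $c_h=\theta h+O(1)$, such that the family
\[
t^{c_h}T^{-h}:\cM_{T^hw}\to\cM_w\qquad(h\in\Gamma)
\]
is tight.
\end{lemma}
\begin{proof}
For $h\in\Gamma_0$, the map $g_h=\gamma_hT^h$ is an equivariant automorphism. At a point $p\in W'$, for any equivariant automorphism $\alpha$, we have
\begin{align*}
g_hg_{h'}g_{h+h'}^{-1}&=\gamma_h(p)\,\gamma_{h'}(T^hp)\,\gamma_{h+h'}(p)^{-1},\\
g_h\alpha g_h^{-1}&=\gamma_h(p)\,\alpha(T^hp)\,\gamma_h(p)^{-1}.
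\end{align*}
By Lemma \ref{lem:disc}, the first expression takes finitely many values as $h$ and $h'$ vary. So the group $G$ generated by the $g_h$ is finitely generated. For each of its generators $\alpha$, the second expression also takes finitely many values. So the $g_h$ lie in finitely many cosets of the centre of $G$.

Write $g_h=u_ht^{c_h}$, with $u_h$ in a finite set and $t^{c_h}$ central. Then $c_h+c_{h'}-c_{h+h'}$ takes finitely many values. Hence the $c_h$ generate a finitely generated abelian group $A$, and $\theta h=\lim_m2^{-m}c_{2^mh}$ defines a homomorphism with $c_h=\theta h+O(1)$. The maps $t^{c_h}T^{-h}=u_h^{-1}\gamma_h$ form a tight family. Finally, extend $\theta$ linearly, and for general $h\in\Gamma$ put $c_h=c_{h'}$, where $h'\in\Gamma_0$ is within bounded distance of $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rel}]
Let $\Lambda\le A$ be a subgroup whose real span contains $\theta(\Gamma_{0l})$ for some $l\ge1$. We claim that, almost everywhere, $\Lambda$ fixes no nonzero element of $\cM$. Otherwise, by ergodicity, there is a section $\chi$ of nonzero fixed elements. For $h\in\Gamma_{0l}$, the elements $c_h$ lie in finitely many cosets of $\Lambda$, and $T^{-h}\chi(T^hp)$ is fixed by $\Lambda$. By Lemma \ref{lem:untwist}, there is then an $n$ such that $\chi(T^hp)$ and $T^{-h}\chi(T^hp)$ both lie in $F_n$ with probability at least $1/2$, for every $h\in\Gamma_{0l}$. Taking $h=v_l(d)$ gives relations with exactly two nonzero entries. This contradicts (b), because $k\ge2$. There are countably many subgroups $\Lambda$, so almost every $p\in W'$ satisfies the claim for all of them.

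Now apply (a) with $j=0$ to a nowhere zero section of $\cM$. Since $\cM$ is closed, there are $n$ and infinitely many $N$ such that, with probability at least $3/4$, there is a relation $(\chi_j)$ with entries in $F_n$ and $\chi_0\ne0$. Put $h_j=v_j(d)$ and $\xi_j=t^{c_{h_j}}T^{-h_j}\chi_j$. By tightness there is $n'$ such that, with probability at least $1/2$ over $p\in W'$ and $d\sim\nu'_N$,
\begin{equation}\label{eq:final}
\sum_jt^{-c_{v_j(d)}}\xi_j=0\quad\text{for some }\xi_j\in F_{n'}(p)\text{ with }\xi_0\ne0 .
\end{equation}
By Fatou's lemma we may fix a typical $p$ for which the set of $d$ satisfying \eqref{eq:final} has $\nu_N$-measure at least $\delta/3$ infinitely often.

There are finitely many tuples $(\xi_j)$ in \eqref{eq:final}. Each gives an exponential datum, with $\mathfrak M=\sum_j\Z[A]\xi_j$ and $\theta_j=-\theta v_j$, and the corresponding $d$ lie in a set $S(C)$. By the claim and Lemma \ref{lem:few}, all solution sets of these data have upper Banach density zero. This contradicts (G2).
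\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

If $\Lambda\le\Gamma$ acts ergodically, its Host--Kra seminorms are defined by
\[
\hk f_1=\Big|\int f\Big|,\qquad\hk f_{m+1}^{2^{m+1}}=\E_{h\in\Lambda}\hk{f\cdot T^h\bar f}_m^{2^m},
\]
where $\E_{h\in\Lambda}$ denotes a F{\o}lner limit. We use the following known facts \cite{HK,FrK,Hos,Gri}.
\begin{enumerate}
\item[(H1)] The seminorms do not depend on the ergodic subgroup $\Lambda$, and do not increase under conditional expectation onto a factor.
\item[(H2)] We have $\hk f_{m+1}=0$ exactly when $f$ is orthogonal to the Host--Kra factor $\mathcal Z_m$, which is an inverse limit of $\Gamma$-nilsystems.
\item[(H3)] Suppose the system is ergodic, and each $\Gamma_{ij}$ is ergodic or of finite index. If $|g_j|\le1$ for all $j$, then for every $i$,
\[
\limsup_N\Big|\E_{d\in[N]^s}\int\prod_jT^{v_j(d)}g_j\Big|\ll\hk{g_i}_{2k}.
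\]
\end{enumerate}
For (H3), van der Corput's inequality bounds the left side by the box seminorm of $g_i$ along the groups $\Gamma_{ij}$, $j\ne i$. In a box seminorm, an ergodic subgroup may be replaced by $\Gamma$. A finite-index subgroup may be replaced by two copies of $\Gamma$, at the cost of a constant factor.

\begin{proposition}[Equality of limits]\label{prop:weak}
Suppose that each $\Gamma_{ij}$ has finite index or acts ergodically on $X$. For bounded $f_0,\dots,f_k$, the averages
\[
\iint\prod_jT^{v_j(d)}f_j\,d\mu\,d\nu_N(d)
\]
converge for every generic sequence $(\nu_N)$, and the limit does not depend on the sequence.
\end{proposition}
\begin{proof}
We may assume that $X$ is ergodic. Let $\lambda$ and $\lambda'$ be joinings on $X^{k+1}$ obtained as subsequential limits of these averages, along the cubes and along $(\nu_N)$ respectively. We must show that $\lambda=\lambda'$.

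Apply (M2) over the trivial factor. By Theorem \ref{thm:rel}, both joinings are determined by their restrictions to the resulting factor, so we may argue by induction along its tower. Limit stages are immediate. Suppose then that the joinings agree on $W^{k+1}$, and that $Y\to W$ is compact for $\Lambda=\Gamma_{ij}$. If $\Lambda$ has finite index, the extension is compact for $\Gamma$, and we replace $\Lambda$ by $\Gamma$. In both cases $\Lambda$ acts ergodically. So, as a $\Lambda$-system, $Y$ is the quotient of an ergodic compact group extension $\wt Y=W\times_\rho K$ by a closed subgroup. Lift $\lambda$ and $\lambda'$ relatively independently to $\Lambda$-invariant measures $\wt\lambda$ and $\wt\lambda'$ on $\wt Y^{k+1}$.

Let $f_0,\dots,f_k$ be functions on $Y$ bounded by $1$, with $\hk{f_l}_{2k+1}=0$ for some $l$. For $g\in K^{k+1}$, let $F_g$ be the right translate of $f_0\otimes\dots\otimes f_k$ by $g$. Right translations commute with $\Lambda$, so they preserve the seminorms. Let $\mathcal I$ be the $\Lambda$-invariant $\sigma$-algebra of $\wt\lambda$. By (H3) and (H1),
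\[
\|\E(F_g\mid\mathcal I)\|_2^2=\E_{h\in\Lambda}\int F_g\cdot T^h\bar F_g\,d\wt\lambda\ll\Big(\E_{h\in\Lambda}\hk{f_l\cdot T^h\bar f_l}_{2k}^{2^{2k}}\Big)^{2^{-2k}}=0 .
\]
So almost every ergodic component $\eta$ of $\wt\lambda$ satisfies $\int F_g\,d\eta=0$ for a countable dense set of $g$. By ergodicity, each marginal of $\eta$ is the measure of $\wt Y$, so this extends by continuity to all $g$.

Two ergodic lifts of one ergodic measure to a compact group extension differ by a right translation \cite{Fur77}. The measures $\wt\lambda$ and $\wt\lambda'$ have the same image in $W^{k+1}$. Hence almost every ergodic component of $\wt\lambda'$ is a translate of some $\eta$ as above. Thus $f_0\otimes\dots\otimes f_k$ has integral zero under both $\lambda$ and $\lambda'$.

By (H2), it remains to compare the joinings on nilsystem factors of $Y$. There, for continuous $f_j$ and each $x$, the map $d\mapsto\prod_jf_j(T^{v_j(d)}x)$ is a nilsequence. So the joinings agree by (G1) and dominated convergence.
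\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $R$ as in Lemma \ref{lem:random}, and let $A_N$ be the average over $R_N$. The averages over $[N]^s$ converge in $L^2$ to some function $A_\infty$ \cite{Aus10}. By Proposition \ref{prop:weak}, $A_N\to A_\infty$ weakly.

Next, $\|A_N\|_2^2$ is an average along $\nu_N\times\nu_N$ for the pattern on $\Z^{2s}$ with points $v_j(d)$ and $v_j(d')$, $1\le j\le k$. Each difference group of this pattern contains some $\Gamma_{ij}$, so it has finite index or acts ergodically. Proposition \ref{prop:weak} therefore gives $\|A_N\|_2\to\|A_\infty\|_2$. Hence $A_N\to A_\infty$ in norm.
\end{proof}

\section{Proof of the random Szemer\'edi theorem}\label{sec:sz}

\begin{proof}[Proof of Theorem \ref{thm:sz}]
Put $v_j=M_j-M_0$. The rank hypothesis says that every $\Gamma_{ij}$ has finite index. By Furstenberg's correspondence principle, it suffices to show that for every system and every set $B$ of positive measure, the quantity
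\[
c(d)=\mu\Big(\bigcap_{j=0}^kT^{-v_j(d)}B\Big)
\]
is positive for some $d\in R$.

We use the multidimensional Szemer\'edi theorem \cite{FK} in its uniform form. There are $n_0$ and $c_0>0$, depending only on $k$ and $\mu(B)$, such that for any commuting measure-preserving $S_1,\dots,S_k$, some $1\le n\le n_0$ satisfies $\mu(B\cap S_1^{-n}B\cap\dots\cap S_k^{-n}B)\ge c_0$. Taking $S_j=T^{v_j(d)}$, we see that every $d\in[N/n_0]^s$ has a multiple $nd\in[N]^s$ with $c(nd)\ge c_0$. Each point arises in this way at most $n_0$ times. By Theorem \ref{thm:main},
\[
\lim_N\E_{d\in R_N}c(d)=\lim_N\E_{d\in[N]^s}c(d)\ge c_0n_0^{-s-1}>0 .\qedhere
\]
\end{proof}

\end{document}
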